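\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\proof}{\noindent{\sc Proof.}\quad}
\newcommand{\qed}{\hfill$\Box$\vskip.2cm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\vp}{\varphi}
\newcommand{\sig}{\sigma}
\newcommand{\pa}{\partial}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\tu}{\tilde u}
\newcommand{\tth}{\tilde\theta}
\newcommand{\trho}{\tilde\rho}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\allowdisplaybreaks

\begin{document}
\title{Global weak solutions in one-dimensional gas dynamics\\
with Chapman--Enskog coefficients, large data and vacuum}
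\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The Navier--Stokes--Fourier system for an ideal gas,
\[
\left\{\begin{array}{l}
\rho_t+(\rho u)_x=0,\\[1mm]
(\rho u)_t+(\rho u^2)_x+(\rho\theta)_x=(\theta^b u_x)_x,\\[1mm]
c(\rho\theta)_t+c(\rho u\theta)_x=k(\theta^b\theta_x)_x+\theta^b u_x^2-\rho\theta u_x,
\end{array}\right.
\]
is studied on a circle and, by reflection, between two insulating walls.
For all $c,k>0$ and all $b\in[\frac12,1]$, the range from hard spheres to Maxwell molecules,
a global weak solution is constructed for data of any size, with vacuum allowed.
The solution conserves energy locally, satisfies the temperature equation without a defect measure,
and obeys the integrated entropy inequality.
\end{abstract}

\section{Introduction}
The planar motion of a viscous and heat-conducting ideal gas is described by
\begin{equation}\label{00}
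\left\{\begin{array}{l}
\rho_t+(\rho u)_x=0,\\[1mm]
(\rho u)_t+(\rho u^2)_x+(\rho\theta)_x=(\mu u_x)_x,\\[1mm]
c(\rho\theta)_t+c(\rho u\theta)_x=(\kappa\theta_x)_x+\mu u_x^2-\rho\theta u_x,
\end{array}\right.
\end{equation}
where $\rho$, $u$ and $\theta$ denote density, velocity and temperature, and $c>0$ is the specific heat.
When (\ref{00}) is derived from the Boltzmann equation, neither the viscosity $\mu$ nor the conductivity $\kappa$ is constant.
For molecules repelling each other with a force proportional to the $(-s)$-th power of their distance,
the Chapman--Enskog expansion gives, in suitable units,
\begin{equation}\label{CE}
\mu=\theta^b\quad\mbox{and}\quad\kappa=k\theta^b,\qquad b=\frac12+\frac2{s-1}
\end{equation}
(\cite{CC}). Hard spheres correspond to $b=\frac12$, Maxwell molecules to $b=1$, and hard potentials to the values in between.

For temperature-independent viscosities there is an extensive large-data theory.
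It starts from the work of Kazhikhov and Shelukhin \cite{KS} on constant coefficients,
and it includes density-dependent viscosities (\cite{Kaw}).
If $\mu$ is constant and $\kappa$ is a power of $\theta$, weak solutions are due to Jenssen and Karper \cite{JK},
and strong solutions to Pan and Zhang \cite{PZ}.
These results rest on the fact that $\mu u_x$ is then the material derivative of a function of $\rho$,
which leads to pointwise bounds for the density.

This structure is lost under (\ref{CE}), and global solvability for large data has long been an open problem in that case
(see the discussions in \cite{JK}, \cite{LYZZ} and \cite{WZ}).
Liu, Yang, Zhao and Zou \cite{LYZZ} obtained global solutions if the adiabatic exponent $1+\frac1c$ is close to $1$,
depending on the data. Wang and Zhao \cite{WZ} and Sun, Zhang and Zhao \cite{SZZ} instead assumed that the exponent in the viscosity
is small, again depending on the data. The same restriction appears in the recent work of Wang and Zhang
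on $H^1$ data (\cite{WaZh1}, \cite{WaZh2}); see also \cite{LLS} for strong solutions in the presence of vacuum.
The theory of weak solutions in \cite{FN} admits large data and temperature-dependent viscosities.
However, it requires a pressure with elastic and radiative components and a viscosity bounded from below,
and it replaces the temperature equation by an inequality.
We know of no result in the literature that covers data of arbitrary size for a fixed ideal gas obeying (\ref{CE}).

For solids, a comparable restriction was removed by Winkler \cite{Win}, who constructed large weak solutions in one-dimensional
thermoviscoelasticity with temperature-dependent viscosity (see \cite{MG} for higher dimensions).
His argument needs no pointwise bounds. It compares the limit of the approximate energy balances with
the result of testing the limit equation by averages of the limit velocity, and lower semicontinuity then yields strong convergence.

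\medskip\noindent
{\bf Main results.}\quad
We carry this approach over to gases. With $\T:=\R/\mathbb Z$ and
\begin{equation}\label{flux}
\sig:=\theta^bu_x-\rho\theta,\qquad q:=\frac k{b+1}(\theta^{b+1})_x,\qquad E:=c\theta+\frac{u^2}2,
\end{equation}
the problem under consideration reads
\begin{equation}\label{0}
\left\{\begin{array}{ll}
\rho_t+(\rho u)_x=0, & x\in\T,\ t>0,\\[1mm]
(\rho u)_t+(\rho u^2)_x=\sig_x, & x\in\T,\ t>0,\\[1mm]
c(\rho\theta)_t+c(\rho u\theta)_x=q_x+\sig u_x,\qquad & x\in\T,\ t>0,\\[1mm]
(\rho,\rho u,\rho\theta)(x,0)=(\rho_0,\rho_0u_0,\rho_0\theta_0)(x),\qquad & x\in\T.
\end{array}\right.
\end{equation}
Our solution concept asks for both forms of the energy equation, and it imposes the constitutive laws also where $\rho=0$.

\begin{defi}\label{dw}
A {\em global weak solution} of (\ref{0}) is a triple of functions $\rho\ge0$, $u$ and $\theta\ge0$ such that
$u$ and $\theta^{b+1}$ belong to $L^1_{loc}([0,\infty);W^{1,1}(\T))$, that
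\[
\{\rho,\ \rho E,\ \rho uE,\ \sig,\ \sig u,\ \sig u_x\}\subset L^1_{loc}(\T\times[0,\infty)),
\]
and that
\begin{equation}\label{w}
-\int_0^\infty\!\!\int_\T\rho G(u,\theta)(\vp_t+u\vp_x)-\int_\T\rho_0G(u_0,\theta_0)\vp(\cdot,0)
=\int_0^\infty\!\!\int_\T(S\vp-F\vp_x)
\end{equation}
for all $\vp\in C_0^\infty(\T\times[0,\infty))$ and each of the four choices
\[
(G,F,S)=(1,0,0),\qquad(u,\sig,0),\qquad(E,q+\sig u,0),\qquad(c\theta,q,\sig u_x).
\]
\end{defi}

In what follows, a quotient $z^2/0$ is read as $0$ if $z=0$, and as $+\infty$ otherwise.

\begin{theo}\label{main}
Let $b\in[\frac12,1]$, $c>0$ and $k>0$. Suppose that $\rho_0\ge0$, $u_0$ and $\theta_0>0$ are measurable on $\T$, with
\begin{equation}\label{init}
0<\int_\T\rho_0\big(1+|\ln\rho_0|+|\ln\theta_0|+\theta_0^2+u_0^4\big)<\infty .
\end{equation}
Then (\ref{0}) has a global weak solution such that for all $T>0$,
\begin{equation}\label{reg}
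\left\{\begin{array}{l}
\rho\,(|\ln\rho|+E^2)\in L^\infty((0,T);L^1(\T)),\qquad \sig\in L^2(\T\times(0,T)),\\[1mm]
u\in L^{5/3}((0,T);W^{1,2}(\T)),\qquad
\{\theta^{b/2},\theta^{1+b/2}\}\subset L^2((0,T);W^{1,2}(\T)),
\end{array}\right.
\end{equation}
and such that for a.e.~$t>0$,
\begin{equation}\label{ent}
\int_\T\rho\ln\frac{\theta^c}\rho\,(\cdot,t)\ \ge\ \int_\T\rho_0\ln\frac{\theta_0^c}{\rho_0}
+\int_0^t\!\!\int_\T\Big\{\frac{u_x^2}{\theta^{1-b}}+\frac{4k}{b^2}\big|(\theta^{b/2})_x\big|^2\Big\}.
\end{equation}
If $\rho_0$ and $\theta_0$ are even and $u_0$ is odd, then the solution can be chosen to have the same symmetry.
\end{theo}

The last statement solves the problem in $(0,\frac12)$ with $u=q=0$ at the endpoints.
By (\ref{ent}), $\theta$ is positive a.e.~in $\{\rho>0\}$.
We make no claim on uniqueness or smoothness, we do not exclude that vacuum forms from positive data,
and soft potentials ($b>1$) are not covered.

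\medskip\noindent
{\bf Main ideas.}\quad
Energy and entropy alone do not make the fluxes in (\ref{w}) integrable.
An attempt to bound $\int\rho E^2$ produces terms such as $\int\rho\theta^{1-b}uq$ and $\int\rho\theta^{2-b}\sig$,
which one would normally treat by means of an upper bound for $\rho$.
In Section \ref{s3} we show instead that, up to errors controlled by the entropy production, these terms are time derivatives
of two-point functionals
\begin{equation}\label{inter}
\int_\T\int_\T\Gamma(x-\tilde x)\,\rho(x)\rho(\tilde x)\,K\big(u(x),\theta(x),u(\tilde x),\theta(\tilde x)\big)\,dx\,d\tilde x .
\end{equation}
Here $\Gamma$ has a jump at $0$, and $K$ couples only states whose temperatures are comparable and
whose velocities differ by at most $\sqrt\theta$. Interaction functionals with such a jump
go back to Glimm \cite{Gl} and, in kinetic theory, to Bony \cite{Bo}.

The second difficulty is vacuum. There the equations contain no time derivatives, so approximate solutions might oscillate
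in time and spoil the nonlinear laws (\ref{flux}); this obstacle is familiar from \cite{Fe}.
In Section \ref{s5} we apply the comparison from \cite{Win} to each vacuum interval, and combine it with
concave renormalizations of the temperature equation. This produces a quantity which measures the oscillations,
vanishes at both ends of the interval, and is monotone in $x$ because $b\le1$.

Finally, Section \ref{s6} identifies the heat source $\sig u_x$ by testing the limit momentum equation with averages of its own
velocity. The temporal Steklov averages of \cite{Win} are here replaced by mass-weighted (Favre) averages in space,
a device also used in \cite{LS}.

\section{Preliminaries. An approximation preserving energy and entropy}\label{s2}
From now on we fix $b,c,k$ and data as in Theorem \ref{main}. Unless otherwise indicated, constants $C$ do not depend on the
approximation index $n\in\N$, spatial integrals are taken over $\T$, and $\|\cdot\|_p$ is the norm in $L^p(\T)$. For $s\ge0$ we let
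\[
\tau_n(s):=\frac s{1+s/n},\qquad\mu_n:=\tau_n^b,\qquad f_n:=\tau_n^{1-b}.
\]
These functions are concave and nondecreasing, we have $\tau_n(s)\le\min\{s,n\}$, and $\mu_n\ge\frac12$ on $[1,\infty)$.
Since $\frac12\le b\le1$, moreover,
\begin{equation}\label{elem}
\mu_n\le1+s,\qquad f_n^2\le1+s,\qquad f_n\le1+\mu_n,\qquad s\mu_n'\le\mu_n,\qquad s|f_n'|+s^2|f_n''|\le Cf_n .
\end{equation}

Let $M:=\int\rho_0$, and let $X_0:(0,M)\to[0,1]$ be the generalized inverse of $x\mapsto\int_0^x\rho_0$,
which maps $dy$ to $\rho_0\,dx$. We divide $\T_M:=\R/M\mathbb Z$ into $n$ cells by the nodes $\frac{jM}n$,
and let $\Pi$ denote averaging over each cell. We pick $0=x_0<\dots<x_n=1$ with $\int_{x_{j-1}}^{x_j}\rho_0=\frac Mn$,
let $X_{0n}$ be the piecewise affine function with $X_{0n}(\frac{jM}n)=x_j$, and set
\[
v_{0n}:=X_{0n}',\qquad u_{0n}:=\Pi(u_0\circ X_0),\qquad\theta_{0n}:=\Pi(\theta_0\circ X_0).
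\]
Then
\begin{equation}\label{i1}
X_{0n}\to X_0\ \mbox{ a.e.},\qquad(u_{0n},\theta_{0n})\to(u_0,\theta_0)\circ X_0\ \mbox{ in }L^2(\T_M),
\end{equation}
and Jensen's inequality shows that
\begin{equation}\label{i2}
\int_{\T_M}(\theta_{0n}^2+u_{0n}^4)\le C,\qquad
\int_{\T_M}(c\ln\theta_{0n}+\ln v_{0n})\ge\int\rho_0\ln\frac{\theta_0^c}{\rho_0}.
\end{equation}
With these initial data, we consider in $\T_M\times(0,n)$ the Lagrangian system
\begin{equation}\label{0n}
\left\{\begin{array}{l}
v_t=\Pi u_y,\qquad u_t=\sig_y,\qquad E_t=(q+\sig u)_y,\\[2mm]
\displaystyle E=c\theta+\frac{u^2}2,\qquad\sig=\frac{\mu_n(\theta)u_y-\tau_n(\theta)}v,\qquad q=\frac{k\mu_n(\theta)\theta_y}v .
\end{array}\right.
\end{equation}
Only the specific volume $v$ is discretized here. We write
$\mathcal W:=L^2((0,n);H^1(\T_M))\cap H^1((0,n);H^{-1}(\T_M))$.

\begin{lem}\label{l1}
For each $n\in\N$, (\ref{0n}) has a weak solution such that $u,E\in\mathcal W$, that $u$, $v$, $\frac1v$ and $\frac1\theta$ are bounded,
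and that $v=\Pi v$ and $\theta$ are positive. We have $\int_{\T_M}v=1$, the integral $\int_{\T_M}E$ is constant, and
\begin{equation}\label{entn}
\frac d{dt}\int_{\T_M}\Big(c\ln\theta+\frac{c\theta}n+\ln v\Big)
=\int_{\T_M}\Big(\frac{u_y^2}{vf_n(\theta)}+\frac{k\mu_n(\theta)\theta_y^2}{v\theta^2}\Big).
\end{equation}
\end{lem}
\proof
Let $\lambda\in(0,1)$, $\underline\theta(t):=e^{-nt/(4c\lambda)}\min\theta_{0n}$ and $\delta:=\underline\theta(n)$.
Given $\hat\theta\in L^2(\T_M\times(0,n))$ and a cellwise constant function $\hat v\in C^0([0,n];\R^n)$, we let $\hat v^\lambda$ be the
truncation of $\hat v$ to $[\lambda,\frac1\lambda]$ and put
\[
a:=\mu_n(\max\{\hat\theta,\delta\})/\hat v^\lambda,\qquad p:=\tau_n(\hat\theta_+)/\hat v^\lambda .
\]
The functions $a$, $\frac1a$ and $p$ are bounded independently of $(\hat v,\hat\theta)$. We successively solve the linear equations
\[
u_t=(au_y-p)_y,\qquad E_t=\Big(\frac kca(E_y-uu_y)+(au_y-p)u\Big)_y,\qquad v_t=\Pi u_y .
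\]
By the energy and $L^\infty$ estimates for uniformly parabolic equations with bounded measurable coefficients
(\cite[Ch.~III]{LSU}), $u$ lies in a fixed bounded subset of $\mathcal W\cap L^\infty$.
Hence $E$ is bounded in $\mathcal W$, and $v$ in $H^1((0,n);\R^n)$.
The map $(\hat v,\hat\theta)\mapsto(v,\theta)$ with $\theta:=\frac1c(E-\frac{u^2}2)$ thus has relatively compact range by the Aubin--Lions lemma.
It is continuous, since along subsequences the coefficients converge a.e.~and the linear problems are uniquely solvable.
Schauder's theorem provides a fixed point.

For this fixed point, let $\sig:=au_y-p$ and $q:=ka\theta_y$. The chain rule in $\mathcal W$ gives
\begin{equation}\label{chain}
\pa_tG=\Big(G_u\sig+\frac{G_\theta}cq\Big)_y+\Big(\frac{G_\theta}c-G_{uu}\Big)\sig u_y
-G_{u\theta}\Big(\sig\theta_y+\frac qcu_y\Big)-\frac{G_{\theta\theta}}cq\theta_y
\end{equation}
whenever $G(u,\theta)$, viewed as a function of $(u,E)$, has bounded and continuous second derivatives on a convex set containing the range of $(u,E)$.
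Note that $\sig u_y\ge-\frac{p^2}{4a}\ge-\frac n{4\lambda}\theta_+$.
Let $\Psi\in C^2(\R)$ be convex and nonincreasing, with bounded derivatives and with zero set $[0,\infty)$. Then
\[
c\frac d{dt}\int_{\T_M}\Psi(\theta-\underline\theta)\le\frac n{4\lambda}\int_{\T_M}|\Psi'(\theta-\underline\theta)|\,(\theta_+-\underline\theta)\le0,
\]
so that $\theta\ge\underline\theta\ge\delta$.

As long as $\lambda\le v\le\frac1\lambda$, we therefore have a solution of (\ref{0n}). It conserves $\int_{\T_M}v=1$ and $\int_{\T_M}E$.
It also satisfies (\ref{entn}), by (\ref{chain}) and the identity $\int_{\T_M}\frac{u_y}v=\int_{\T_M}\frac{\Pi u_y}v=\frac d{dt}\int_{\T_M}\ln v$.
In particular, $\int_{\T_M}\ln v\ge-C$ independently of $\lambda$.
As $v$ is constant on each cell, it is thereby confined to a compact subset of $(0,\infty)$ that depends on $n$ but not on $\lambda$.
For small $\lambda$, the truncation hence never becomes active.
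\qed

We now return to Eulerian variables. Let $w(\cdot,t)$ be the piecewise affine interpolant of $u(\cdot,t)$ at the nodes, and let
$X(y,t):=X_{0n}(y)+\int_0^tw(y,s)ds$. Since $w_y=\Pi u_y$, we have $X_y=v$, and $X(\cdot,t):\T_M\to\T$ is bi-Lipschitz.
From now on, $\rho:=\frac1v$, $u$, $\theta$, $w$, $E$, $\sig$ and $q$ are regarded as functions of $(x,t)=(X(y,t),t)$, so that $dy=\rho\,dx$.
Until the end of Section \ref{s3} we omit the index $n$, and write $\tau,\mu,f$ for $\tau_n(\theta),\mu_n(\theta),f_n(\theta)$. Thus
\begin{equation}\label{const}
u_x=\frac\sig\mu+\rho f,\qquad\theta_x=\frac q{k\mu},\qquad\|w\|_\infty\le\|u\|_\infty .
\end{equation}
For $G=G(u,\theta)$, we define a flux and a source by
\[
F[G]:=G_u\sig+\frac{G_\theta}cq,\qquad
S[G]:=\Big(\frac{G_\theta}c-G_{uu}\Big)\sig u_x-G_{u\theta}\Big(\sig\theta_x+\frac qcu_x\Big)-\frac{G_{\theta\theta}}cq\theta_x .
\]
A tilde indicates evaluation at a second point $\tilde x$. For $K=K(u,\theta,\tu,\tth)$, the expressions $F[K]$ and $S[K]$ refer to the first pair of
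variables, and $\tilde F[K]$ and $\tilde S[K]$ to the second.

\begin{lem}\label{l2}
Fix $n$, and let $\Sigma:=[-\sup|u|,\sup|u|]\times[\inf\theta,\infty)$.

i) \ If $G\in C^2(\Sigma)$ and $|\pa_u^i\pa_\theta^jG|\le C(n)\theta^{2-\frac i2-j}$ for $i+j\le2$, then
\begin{equation}\label{one}
(\rho G)_t+(\rho wG)_x=F[G]_x+S[G].
\end{equation}

ii) \ Let $K\in C^2(\Sigma\times\Sigma)$ change sign when the two states are exchanged, vanish unless $\frac\theta3\le\tth\le3\theta$,
and obey the bounds in i). Then
\begin{equation}\label{two}
(\rho\trho K)_t+(\rho\trho wK)_x+(\rho\trho\tilde wK)_{\tilde x}=(\trho F[K])_x+(\rho\tilde F[K])_{\tilde x}+\trho S[K]+\rho\tilde S[K].
\end{equation}
All fluxes and sources are integrable, and both identities can be tested by Lipschitz functions on any time interval $[0,t]\subset[0,n]$.
\end{lem}
\proof
We use (\ref{chain}) with $G=\int_0^\theta\tau_L$ for $L\in\N$. Since $\theta\in L^\infty((0,n);L^2)\cap L^2((0,n);H^1)$,
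this bounds $\iint\tau_L(\theta)\sig u_y$ independently of $L$.
As $u_y^2\le C(n)(\sig u_y+C(n))$, we infer that $\theta u_y^2$ is integrable. Hence so is
\[
\theta^2+\theta(\sig^2+u_y^2)+q^2+\theta_y^2 ,
\]
and up to a constant this function dominates $G$ as well as the flux and the source in (\ref{chain}).
Applying (\ref{chain}) to $\zeta(\frac\theta L)G$ with a cut-off function $\zeta$, and letting $L\to\infty$, we obtain (\ref{chain}) for $G$.
Testing it by $\vp(X(y,t),t)$ yields (\ref{one}).
For (\ref{two}) we argue in the same way on $\T_M\times\T_M$, applying the chain rule to $(u,E,\tu,\tilde E)$ and
$\zeta(\frac{\theta+\tth}L)K$.
\qed

Our estimates will involve the two dissipation densities
\[
D:=\frac{u_x^2}f+\frac{k\mu\theta_x^2}{\theta^2}\qquad\mbox{and}\qquad H:=\frac{q^2+(1+E)\sig^2}\mu .
\]
By the previous proof, $H$ is integrable for each fixed $n$. For $D$, a uniform bound is immediate.

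\begin{lem}\label{l3}
We have
\begin{equation}\label{b1}
\sup_{t\le n}\int\rho(1+E+|\ln\rho|)+\int_0^n\!\!\int D\le C
\end{equation}
and
\begin{equation}\label{b2}
\int_0^T\big(\|\mu\|_\infty+\|u\|_\infty\big)\le C(T)\qquad\mbox{for all }n\ge T .
\end{equation}
\end{lem}
\proof
Since $\ln\theta\le\theta$ and $\int_{\T_M}(\ln v)_+\le1$, Lemma \ref{l1} and (\ref{i2}) imply (\ref{b1}). In particular,
\begin{equation}\label{pt}
\min_\T E(\cdot,t)\le\frac1M\int\rho E\le C\qquad\mbox{for a.e.~}t.
\end{equation}
As $|(\sqrt\mu)_x|\le C\sqrt D$ by (\ref{elem}), it follows that $\|\mu\|_\infty\le C+C\int D$.
Likewise, $\|u\|_\infty\le C+\|u_x\|_1\le C+\int(f+D)$, where $f\le1+\mu$.
\qed

\section{An interaction functional. Estimates beyond the energy level}\label{s3}
The next lemma contains our main estimate. It will be used with $\phi\equiv\psi\equiv1$ in Lemma \ref{l5},
and with $\phi$ supported in the vacuum region in Lemma \ref{l8}.

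\begin{lem}\label{l4}
Let $T>0$, $L>0$, $\phi\in C^1(\T\times[0,T])$ and $n\ge T$, and put
\[
\mathfrak m:=\sup_{t\le T}\int_{\{x\,|\,(x,t)\in\supp\phi\}}\rho(1+E).
\]
Suppose that $\psi\in C^2((0,\infty))$ satisfies $|s^j\psi^{(j)}(s)|\le L$ for $j\le2$ and $s>0$.
Then for each $\omega\in\{\sig,\ \theta\sig,\ u^2\sig,\ uq\}$,
\begin{equation}\label{key}
\bigg|\int_0^t\!\!\int\phi^2\psi(\theta)\rho f\omega\bigg|\le C(T,L,\phi)\,\mathfrak m\,\bigg(1+\int_0^t\!\!\int H\bigg)^{\frac12}
\qquad\mbox{for all }t\le T .
\end{equation}
\end{lem}
\proof
According to the four choices of $\omega$, we let $P$ be the polynomial
\[
u-\tu,\qquad\tfrac12(\theta+\tth)(u-\tu),\qquad u\tu(u-\tu)\qquad\mbox{or}\qquad\tfrac c2(u+\tu)(\theta-\tth).
\]
We fix $\chi\in C_0^\infty((-\frac14,\frac14))$ with $\chi(0)=1$ and define
\[
K:=(\psi f_n)\Big(\frac{\theta+\tth}2\Big)\cdot\chi\bigg(\frac{(u-\tu)^2}{\theta+\tth}+\frac{(\theta-\tth)^2}{(\theta+\tth)^2}\bigg)\cdot P .
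\]
Then $K$ is antisymmetric, and
\begin{equation}\label{diag}
K=0\quad\mbox{and}\quad F[K]=\psi(\theta)f\omega\qquad\mbox{for }\tilde x=x .
\end{equation}
On the support of $K$ we have $\frac\theta3\le\tth\le3\theta$ and $|u-\tu|\le\sqrt\theta$, and hence $E\le C\tilde E$.
Inspection of the four polynomials shows that $|\pa_u^i\pa_\theta^jP|\le C(1+\tilde E)\theta^{\frac12-\frac i2-j}$ there.
The same derivatives of the other two factors are bounded by $Cf\theta^{-\frac i2-j}$ and $C\theta^{-\frac i2-j}$, respectively,
due to (\ref{elem}) and the inequality $f_n(2\theta)\le2f_n(\theta)$. Therefore,
\begin{equation}\label{sym}
|\pa_u^i\pa_\theta^jK|\le C(1+\tilde E)\,f\,\theta^{\frac12-\frac i2-j}\qquad\mbox{for }i+j\le2,
\end{equation}
and Lemma \ref{l2} ii) applies.
Now $f^2\le1+\theta$, $\frac{f^2}\theta\le2+\frac1{\theta^2}$ and $\frac{q^2}{\mu\theta^2}\le kD$, while $\frac\mu\theta\le\frac1f$. Thus
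\[
f\Big(|\sig|+\frac{|q|}{\sqrt\theta}\Big)\le C\sqrt{\mu(H+D)}\qquad\mbox{and}\qquad
\frac{|u_x|}{\sqrt\theta}+\frac{|\theta_x|}\theta\le C\sqrt{\frac D\mu}.
\]
Up to the factor $C(1+\tilde E)$, (\ref{sym}) bounds $|F[K]|$ by the first of these expressions, and $|S[K]|$ by their product. Consequently,
\begin{equation}\label{KFS}
|K|\le C(1+\tilde E)(1+E),\qquad|F[K]|+|S[K]|\le C(1+\tilde E)\sqrt{H+D}\,\sqrt{\mu+D}.
\end{equation}

Let $\Gamma$ be the odd $1$-periodic function with $\Gamma(z)=\frac12-z$ on $(0,1)$, so that $\Gamma'=\delta_0-1$ on $\T$.
We test (\ref{two}) by $\Phi:=\Gamma(x-\tilde x)\phi\tilde\phi$.
This is justified by mollifying $\Gamma$, because for fixed $n$ and a.e.~$t$ the functions $u,\theta,w$ are continuous and $\rho$ is piecewise constant,
and because the proof of Lemma \ref{l2} supplies an integrable majorant.
Exchanging $x$ and $\tilde x$ shows that corresponding terms with and without tilde contribute equally.
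By (\ref{diag}), the Dirac mass in $\Phi_x$ only acts on $\trho F[K]$.
With the bounded remainder $\Phi^\sharp:=(\Gamma(x-\tilde x)\phi_x-\phi)\tilde\phi$ of $\Phi_x$, we obtain
\begin{align*}
2\int_0^t\!\!\int\phi^2\psi(\theta)\rho f\omega
={}&-\bigg[\iint\rho\trho K\Phi\bigg]_0^t+\int_0^t\!\!\iint\rho\trho K(\Phi_t+2w\Phi^\sharp)\\
&+2\int_0^t\!\!\iint\trho\,\big(S[K]\Phi-F[K]\Phi^\sharp\big).
\end{align*}
In each term on the right we use (\ref{KFS}), and integration in $\tilde x$ yields the factor $\mathfrak m$.
By (\ref{b1}), the right-hand side is thus bounded in modulus by
\[
C\mathfrak m\bigg\{1+\int_0^t(1+\|w\|_\infty)+\bigg(\int_0^t\!\!\int(H+D)\bigg)^{\frac12}\bigg(\int_0^t\!\!\int(\mu+D)\bigg)^{\frac12}\bigg\},
\]
and (\ref{key}) follows from Lemma \ref{l3}.
\qed

We can now carry out a testing procedure which is classical for constant viscosity (\cite{KS}), without knowing any bound on $\rho$.

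\begin{lem}\label{l5}
For all $T>0$ and $n\ge T$,
\begin{equation}\label{high}
\sup_{t\le T}\int\rho E^2+\int_0^T\!\!\int H\le C(T).
\end{equation}
\end{lem}
\proof
For $B>0$, let $G:=\frac1cE^2-\frac c2\theta^2+\frac B4u^4+\frac12u^2$, so that $G\ge\frac1{2c}E^2$. Then
\[
-S[G]=\frac2c(q+\sig u)(c\theta_x+uu_x)+(1+\theta+3Bu^2)\sig u_x-q\theta_x .
\]
Inserting (\ref{const}), we see that
\begin{align*}
-S[G]={}&\frac1\mu\bigg\{\frac{q^2}k+\Big(\frac2c+\frac2k\Big)qu\sig+\Big(1+\theta+\Big(3B+\frac2c\Big)u^2\Big)\sig^2\bigg\}\\
&+\rho f\bigg\{\frac2cuq+\sig+\theta\sig+\Big(3B+\frac2c\Big)u^2\sig\bigg\}.
\end{align*}
If $B=B(c,k)$ is large, then the first line is at least $c_1H$ with some $c_1>0$.
Each summand in the second line is covered by Lemma \ref{l4} with $\phi\equiv\psi\equiv1$.
Integrating (\ref{one}) and using (\ref{i2}) and (\ref{b1}), we find that
\[
\frac1{2c}\int\rho E^2(\cdot,t)+c_1\int_0^t\!\!\int H\le C+C(T)\bigg(1+\int_0^t\!\!\int H\bigg)^{\frac12}\qquad\mbox{for all }t\le T.
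\]
Young's inequality turns this into (\ref{high}).
\qed

Let us record the resulting bounds on the fluxes. We abbreviate
\[
\Lambda_n(s):=k\int_0^s\mu_n,\qquad R:=\sqrt{\Lambda_n(\theta)},\qquad N(t):=1+\int(D+H)(\cdot,t),
\]
so that $q=(R^2)_x$ and $\int_0^TN\le C(T)$.

\begin{lem}\label{l6}
Let $n\ge T$. Then
\begin{equation}\label{ux}
|u_x|\le C\sqrt{D+H}+\rho f,
\end{equation}
and with $C=C(T)$ we have, for a.e.~$t\le T$,
\begin{gather}
\|\sig\|_2+\|u\|_{W^{1,1}}+\|\sqrt\mu\,\theta\|_{W^{1,2}}+\|R\|_{W^{1,2}}+\|\theta\|_\infty\le CN^{\frac12},\label{c1}\\
\|u_x\|_2\le CN^{\frac35},\qquad\|q\|_2+\|\sig u\|_2+\|R^2\|_\infty\le CN^{\frac23},\qquad\|\mu u_x\|_2\le CN^{\frac{14}{15}}.\label{c2}
\end{gather}
\end{lem}
\proof
Where $\theta\le1$ we have $|u_x|\le\sqrt D$, and elsewhere we use (\ref{const}) together with $\mu\ge\frac12$. This gives (\ref{ux}).
By concavity, $\frac k2\theta\mu\le R^2\le k\theta\mu$. In view of (\ref{elem}), therefore,
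\[
\sig^2+|(\sqrt\mu\,\theta)_x|^2\le CH,\qquad R_x^2\le\frac{Cq^2}{\theta\mu}\le C(H+D),\qquad\theta\le1+\sqrt{2\mu}\,\theta .
\]
Since $\int\rho f\le C$, (\ref{c1}) now follows from (\ref{pt}).
In particular $\tau^{2+b}\le\mu\theta^2\le CN$, whence $\mu\le CN^{\frac13}$ and $f\le CN^{\frac15}$.
As $u_x^2\le fD$ and $q^2+\sig^2u^2\le C\mu H$, this implies (\ref{c2}).
\qed

\section{Construction of limit functions}\label{s4}
We now restore the index $n$. By (\ref{b1}), (\ref{high}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{UI}
\big\{\rho_n(1+E_n)(\cdot,t)\ \big|\ t\le T\le n\big\}\quad\mbox{is uniformly integrable on $\T$ for each }T>0.
\end{equation}
This is enough to obtain compactness wherever mass is present.

\begin{lem}\label{l7}
There are a subsequence and functions $\rho\ge0$ and $u$ such that $\rho_n(\cdot,t)\wto\rho(\cdot,t)$ in $L^1(\T)$,
locally uniformly in $t\ge0$, and $u_n\wto u$ in $L^{5/3}_{loc}([0,\infty);W^{1,2}(\T))$. Moreover:

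i) \ The sequences $(u_n)$ and $(\theta_n)$ converge locally in measure on $\{\rho>0\}$.

ii) \ The set $\cV:=\{(x,t)\in\T\times(0,\infty)\,|\,x\notin\supp\rho(\cdot,t)\}$ is open, and for every compact $\mathcal K\subset\cV$,
\begin{equation}\label{small}
\sup_t\int_{\{x\,|\,(x,t)\in\mathcal K\}}\rho_n(1+E_n)\to0 .
\end{equation}
\end{lem}
\proof
Let $G\in\{1,u,E\}$ and $\vp\in C^1(\T)$. Then $S[G]=0$, so that (\ref{one}) and Lemma \ref{l6} give
$|\frac d{dt}\int\rho_nG(u_n,\theta_n)\vp|\le C(T,\vp)N_n^{2/3}$.
By (\ref{UI}) and the Arzel\`a--Ascoli theorem, along a subsequence
$(\rho_n,\rho_nu_n,\rho_nE_n)(\cdot,t)\wto(\rho,m,e)(\cdot,t)$ in $L^1(\T)$, locally uniformly in $t$.
The weak convergence of $u_n$ results from Lemma \ref{l6}.

i) \ Fix $L>0$ and a time $t$ outside a null set. Along any subsequence with $N_n(t)\le L$, (\ref{c1}) and (\ref{c2}) show that
$(u_n,R_n)(\cdot,t)$ is relatively compact in $C^0(\T)$, and that $\theta_n(\cdot,t)$ is bounded.
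Since $\Lambda_n(s)\to\frac k{b+1}s^{b+1}$ locally uniformly, also $\theta_n(\cdot,t)$ is relatively compact.
Every cluster point $(u_*,E_*)$ of $(u_n,E_n)(\cdot,t)$ satisfies $\rho u_*=m$ and $\rho E_*=e$ at time $t$. Hence
\[
1_{\{N_n\le L\}}\Big(\Big|u_n-\frac m\rho\Big|+\Big|E_n-\frac e\rho\Big|\Big)\to0\qquad\mbox{a.e.~in }\{\rho>0\}.
\]
As $|\{N_n>L\}\cap(0,T)|\le C(T)/L$, the claim follows.

ii) \ Suppose that $\rho(\cdot,t_0)=0$ a.e.~in $(x_0-2d,x_0+2d)$. By (\ref{c1}), $|X_n(y,t)-X_n(y,t_0)|\le C|t-t_0|^{\frac12}\le d$
for all $t$ in a neighborhood of $t_0$ which does not depend on $n$. For these $t$,
\[
\int_{x_0-d}^{x_0+d}\rho_n(\cdot,t)\le\int_{x_0-2d}^{x_0+2d}\rho_n(\cdot,t_0)\to0 .
\]
Thus $\cV$ is open, and (\ref{small}) follows from (\ref{high}) and a finite covering.
\qed

Along a further subsequence, $z_n:=(u_n,R_n,u_{nx},R_{nx})$ generates a Young measure $(\nu_{x,t})$.
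We denote its variables by $(U,R,\xi,\eta)\in\R\times[0,\infty)\times\R^2$, and integration against $\nu_{x,t}$ by $\av\cdot$.
We shall use three standard facts (see \cite{Ba}), valid on any bounded measurable set and for continuous $\Psi$:
\begin{itemize}
\item If $(g_n)$ is uniformly integrable and $g_n-\Psi(z_n)\to0$ in measure, then $g_n\wto\av\Psi$ in $L^1$.
\item If $g_n\ge0$, $\Psi\ge0$ and $g_n-\Psi(z_n)\to0$ in measure, then $\iint\av\Psi\le\liminf\iint g_n$.
\item A component of $z_n$ converges in measure if and only if its marginal is a Dirac mass a.e.
\end{itemize}
Let $\beta:=\frac{2b}{b+1}\in(0,1]$. Inside brackets, and throughout the proof of Lemma \ref{l9}, we write
\[
\mu=\mu(R):=\Big(\frac{b+1}k\Big)^{\frac\beta2}R^\beta ,
\]
and we note that $\mu_n(\theta_n)-\mu(R_n)\to0$ locally in measure. By Lemma \ref{l6}, we have $\av U=u$, $\av\xi=u_x$ and
\begin{equation}\label{ch}
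\av{\Psi(U)}_x=\av{\Psi'(U)\xi},\qquad\av{\Psi(R)}_x=\av{\Psi'(R)\eta},\qquad\av{R^2}_x=2\av{R\eta}
\end{equation}
for all $\Psi\in C^1$ with bounded derivative.
Since $u_n^2$ and $u_nu_{nx}$ are locally bounded in $L^1$ by (\ref{c1}), the functions $\av{U^2}$ and $\av{|U\xi|}$ are locally integrable.
By dominated convergence, the first identity in (\ref{ch}) therefore extends to $\Psi(U)=U^2$.

\section{Excluding oscillations in the vacuum region}\label{s5}
In $\cV$, the balance laws become stationary relations for the Young measure.

\begin{lem}\label{l8}
The function $g:=\av{\xi^2+\mu^2\xi^2+\eta^2}$ is integrable over $\cV\cap\{t<T\}$ for all $T>0$. In $\mathcal D'(\cV)$ we have
\begin{equation}\label{v1}
\av{\mu\xi}_x=0,\qquad\av{R^2}_{xx}+\av{\mu\xi U}_x=0
\end{equation}
and, for all $\delta>0$ and $j\in\{0,1,3\}$,
\begin{equation}\label{v2}
\av{\frac{2R\eta}{(R+\delta)^j}}_x+\av{\frac{\mu\xi^2}{(R+\delta)^j}+\frac{2jR\eta^2}{(R+\delta)^{j+1}}}\le0 .
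\end{equation}
\end{lem}
\proof
By (\ref{small}) and (\ref{b2}),
\begin{equation}\label{v0}
\rho_n(1+E_n)(1+|w_n|)\to0\qquad\mbox{in }L^1_{loc}(\cV).
\end{equation}
In particular, $\rho_nf_n(\theta_n)$ and $\sig_n-\mu(R_n)u_{nx}$ tend to $0$ locally in measure on $\cV$.
The statement on $g$ therefore follows from the $L^2$ bounds for $(|u_{nx}|-\rho_nf_n(\theta_n))_+$, $\sig_n$ and $R_{nx}$ in Lemma \ref{l6}.
By the same lemma, $\sig_n$, $\sig_nu_n$ and $q_n$ are uniformly integrable, so that (\ref{one}) with $G=u$ and $G=E$ gives (\ref{v1}).

Next, let $\psi_n:=(\sqrt{\Lambda_n}+\delta)^{-j}$. Since $0\le s^2\Lambda_n''\le s\Lambda_n'\le2\Lambda_n$, these functions satisfy the
hypothesis of Lemma \ref{l4} with some $L=L(\delta)$. For $G:=c\int_0^\theta\psi_n$, (\ref{const}) yields
\[
F[G]=\frac{2R_nR_{nx}}{(R_n+\delta)^j},\qquad
S[G]=\frac{\sig_n^2}{\mu_n(\theta_n)(R_n+\delta)^j}+\frac{2jR_nR_{nx}^2}{(R_n+\delta)^{j+1}}+\rho_n(\psi_nf_n)(\theta_n)\sig_n .
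\]
We test (\ref{one}) by $\phi^2$ with $\phi\in C_0^\infty(\cV)$. The left-hand side tends to $0$ by (\ref{v0}).
The contribution of the last summand in $S[G]$ tends to $0$ by Lemma \ref{l4}, (\ref{high}) and (\ref{small}).
The flux $F[G]$ is uniformly integrable, and the remaining two summands are nonnegative.
In the first of them we replace $\mu_n(\theta_n)$ by $\mu_n(\theta_n)+\delta'$, use lower semicontinuity, and then let $\delta'\searrow0$.
This proves (\ref{v2}) for test functions of the form $\phi^2$.
An arbitrary $0\le\vp\in C_0^\infty(\cV)$ is the limit of $(\zeta\sqrt{\vp+\varepsilon})^2$ as $\varepsilon\searrow0$, where $\zeta\in C_0^\infty(\cV)$
equals $1$ on $\supp\vp$.
\qed

These relations leave no room for oscillations. In the following proof, the derivative of the covariance $Z$ is the difference between
the limit of the tested momentum equations and the tested limit equation.

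\begin{lem}\label{l9}
There is $\theta\ge0$ such that $\theta_n\to\theta$ locally in measure on $\T\times[0,\infty)$, and such that
$u_n\to u$ locally in measure on $\{\rho>0\}\cup\{\theta>0\}$.
\end{lem}
\proof
We introduce
\[
r:=\av R,\qquad A:=\av{R^2},\qquad V:=A-r^2,\qquad Y:=\av{U^2}-u^2,\qquad B_\delta:=\av{\frac{R^2}{(R+\delta)^2}}
\]
for $\delta\in\{1,\frac12,\frac13,\dots\}$. For a.e.~$t$, these functions belong to $W^{1,1}(\T)$ by (\ref{ch}).
By Lemma \ref{l7} i) and continuity,
\begin{equation}\label{edge}
V=Y=0\quad\mbox{and}\quad B_\delta=\frac{r^2}{(r+\delta)^2}\qquad\mbox{on }\supp\rho(\cdot,t).
\end{equation}
As (\ref{v1}) and (\ref{v2}) contain no time derivatives, for a.e.~$t$ they hold on $\T\setminus\supp\rho(\cdot,t)$, and $g(\cdot,t)$ is integrable there.
We fix such a time and a component $I=(a_1,a_2)$ of this set. Its endpoints lie in $\supp\rho(\cdot,t)$, because $M>0$.
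It is sufficient to show that
\begin{equation}\label{alt}
\mbox{either}\quad A\equiv0\ \mbox{ in }I,\qquad\mbox{or}\quad V\equiv Y\equiv0\ \mbox{ in }I .
\end{equation}
Indeed, then $R_n\to r$ locally in measure, and the lemma follows with $\theta$ defined by $\frac k{b+1}\theta^{b+1}=r^2$.

{\em Step 1: Positivity.}
By (\ref{v2}) with $j=0$ and $j=3$, the functions $A$ and $B_\delta$ are concave in $I$.
Suppose that $r(a_1)=0$. Then $A(a_1)=0$, and the inequality $|A_x|\le2\sqrt{Ag}$ gives
$A(x)\le(x-a_1)\int_{a_1}^xg=o(x-a_1)$ as $x\searrow a_1$. A nonnegative concave function with this property vanishes identically.
The same applies if $r(a_2)=0$. We may hence assume that $r$ is positive at both endpoints.
Then (\ref{edge}) and concavity imply that $B_\delta\to1$ in $I$ as $\delta\searrow0$. In other words,
\begin{equation}\label{pos}
\nu_{x,t}(\{R>0\})=1\qquad\mbox{for a.e.~}x\in I .
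\end{equation}

{\em Step 2: A monotone quantity.}
From (\ref{v2}) with $j=0$, and with $j=1$ and $\delta\searrow0$, we obtain that
\[
-A_{xx}\ge\av{\mu\xi^2}\qquad\mbox{and}\qquad-2r_{xx}\ge\av{\frac{\mu\xi^2+2\eta^2}R}\qquad\mbox{in }\mathcal D'(I).
\]
In particular, $r$ is concave and the right-hand sides are locally integrable.
Since $r_x^2=\av\eta^2\le r\av{\eta^2/R}$ by the Cauchy--Schwarz inequality,
\[
-(r^2)_{xx}=-2rr_{xx}-2r_x^2\ge\av R\av{\frac{\mu\xi^2}R}.
\]
Now let
\[
Z:=\av{\mu\xi(U-u)}\qquad\mbox{and}\qquad W:=V_x+2Z .
\]
According to (\ref{v1}), $Z_x=-A_{xx}-\av{\mu\xi}\av\xi$. Therefore,
\begin{align}
W_x&=-A_{xx}-(r^2)_{xx}-2\av{\mu\xi}\av\xi\nonumber\\
&\ge\av{\mu\xi^2}+\av R\av{\frac{\mu\xi^2}R}-2\av{\mu\xi}\av\xi=\iint Q\,d\nu_{x,t}\,d\nu_{x,t},\label{mono}
\end{align}
where, with $(\tilde R,\tilde\xi)$ denoting the variables of the second integration and $\tilde\mu:=\mu(\tilde R)$,
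\[
Q:=\frac{R+\tilde R}2\Big(\frac\mu R\xi^2+\frac{\tilde\mu}{\tilde R}\tilde\xi^2\Big)-(\mu+\tilde\mu)\xi\tilde\xi .
\]
For $R,\tilde R>0$ and $z:=R/\tilde R$, the determinant of this quadratic form in $(\xi,\tilde\xi)$ equals
\[
\frac{\mu\tilde\mu}4\big(z+z^{-1}-z^\beta-z^{-\beta}\big).
\]
If $\beta<1$ and $z\ne1$, the form is thus positive definite. If $\beta=1$ or $z=1$, then $Q=\frac12(\mu+\tilde\mu)(\xi-\tilde\xi)^2$.
In all cases,
\begin{equation}\label{Q}
Q\ge0,\qquad\mbox{and}\qquad Q=0\ \mbox{ only if }\ \xi=\tilde\xi .
\end{equation}
Hence $W$ is nondecreasing in $I$.

{\em Step 3: Conclusion.}
By (\ref{ch}), $V_x=2\av{(R-r)\eta}$ and $Y_x=2\av{(U-u)\xi}$. Thus $|V_x|\le2\sqrt{Vg}$, $|Y_x|\le2\sqrt{Yg}$ and $|Z|\le\sqrt{Yg}$.
In view of (\ref{edge}), both $\sqrt{V(x)}$ and $\sqrt{Y(x)}$ are bounded by $\int_{a_1}^x\sqrt g$, so that
\[
\frac1h\int_{a_1}^{a_1+h}|W|\le\frac4h\bigg(\int_{a_1}^{a_1+h}\sqrt g\bigg)^2\le4\int_{a_1}^{a_1+h}g\to0\qquad\mbox{as }h\searrow0 .
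\]
The same holds at $a_2$, and monotonicity forces $W\equiv0$.
By (\ref{mono}), (\ref{pos}) and (\ref{Q}), the $\xi$-marginal of $\nu_{x,t}$ is then a Dirac mass for a.e.~$x\in I$.
This gives $Y_x=0$ and hence $Y\equiv0$. It follows that $Z\equiv0$, so that $V_x=W=0$ and $V\equiv0$. This proves (\ref{alt}).
\qed

We can now pass to the limit in the three conservation laws. From here on, $\sig$, $q$ and $E$ are defined through (\ref{flux}), and $f:=\theta^{1-b}$.

\begin{lem}\label{l10}
The triple $(\rho,u,\theta)$ satisfies (\ref{reg}) and (\ref{ent}). We have $\theta^{b+1}\in L^1_{loc}([0,\infty);W^{1,1}(\T))$,
the function $\sig u$ is locally integrable, and (\ref{w}) holds for $G\in\{1,u,E\}$. Moreover,
\begin{equation}\label{G}
\cG:=\bigg(\frac{u_x^2}f+\frac{(1+\theta)\sig^2}{\theta^b}+\big|(\theta^{1+b/2})_x\big|^2\bigg)^{\frac12}\in L^2_{loc}(\T\times[0,\infty)).
\end{equation}
\end{lem}
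\proof
All limits below are taken on $\T\times(0,T)$ with arbitrary $T>0$. We first claim that
\begin{equation}\label{rl}
\rho_n\Psi(u_n,\theta_n)\wto\rho\Psi(u,\theta)\quad\mbox{in }L^1\qquad\mbox{if $\Psi$ is continuous and }|\Psi|\le C(1+E)^{\frac32}.
\end{equation}
For bounded $\Psi$, this follows on $\{\rho>0\}$ from Lemma \ref{l9} and (\ref{UI}), and on $\{\rho=0\}$ from the fact that $\rho_n\to0$ in $L^1$ there.
Truncation and (\ref{high}) extend it to the general case, and also give the bound for $\rho E^2$ in (\ref{reg}).

On the image $J$ of a cell we have $|w_n-u_n|\le\int_J|u_{nx}|$, and $\int_J\rho_n(1+E_n)\le Cn^{-\frac12}$ by (\ref{high}).
Summing over the cells and using (\ref{c1}), we see that $\rho_n(1+E_n)(w_n-u_n)\to0$ in $L^1$.
Together with (\ref{rl}), this identifies the convective terms.
The pressure converges weakly to $\rho\theta$, because $0\le\theta_n-\tau_n(\theta_n)\le\theta_n^2/n$.
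By Lemma \ref{l6} and Lemma \ref{l9}, $\mu_n(\theta_n)u_{nx}\wto\av{\mu\xi}=\theta^bu_x$ and $q_n=(R_n^2)_x\wto q$ in $L^1$.
In particular, $\sig_n\wto\sig$ in $L^2$.

The sequence $(\sig_nu_n)$ is uniformly integrable. On $\{\theta>0\}$ it converges weakly to $\sig u$ by Lemma \ref{l9} and Egorov's theorem.
On $\{\theta=0\}$, we have $|\sig_n|(1+|u_n|)\le C\sqrt{\mu_n(\theta_n)H_n}\to0$ in measure, so that $\sig=0$ and $\sig_nu_n\to0$ there.
Since the initial terms converge by (\ref{i1}), (\ref{one}) yields (\ref{w}) for $G\in\{1,u,E\}$.

By (\ref{b1}), (\ref{c1}) and Lemma \ref{l9},
\[
\int_0^{\theta_n}\frac{\sqrt{\mu_n(s)}}s\,ds\wto\frac2b\theta^{b/2}\quad\mbox{and}\quad\sqrt{\mu_n(\theta_n)}\,\theta_n\wto\theta^{1+b/2}
\qquad\mbox{in }L^2((0,T);W^{1,2}(\T)).
\]
The function $(z,a)\mapsto z^2/a$ is convex and lower semicontinuous on $\R\times[0,\infty)$.
Applying this to $(u_{nx},f_n(\theta_n))$ and $(\sig_n,\frac{\mu_n(\theta_n)}{1+\theta_n})$ proves (\ref{G}).
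It also shows that the double integral in (\ref{ent}) is at most $\liminf\int_0^t\int D_n$.

Finally, $\rho\mapsto\rho\ln\rho$ is convex, which completes the proof of (\ref{reg}),
and $(\rho,z)\mapsto c\rho\ln\frac z\rho-\rho\ln\rho$ is concave and upper semicontinuous.
We integrate (\ref{entn}), use (\ref{i2}), average over an arbitrary interval of final times, and let $n\to\infty$.
As $(\rho_n,\rho_n\theta_n)\wto(\rho,\rho\theta)$ in $L^1$, this gives (\ref{ent}).
\qed

\section{The temperature equation. Proof of Theorem \ref{main}}\label{s6}
It remains to show that kinetic energy is converted into heat exactly at the rate $\sig u_x$.
We do not know that $u_x$ is square integrable in space and time. The following inequality serves as a substitute.

\begin{lem}\label{l11}
For all $T>0$, a.e.~$t\in(0,T)$ and every closed interval $I\subset\T$,
\[
\int_I|u_x|\le C(T)\Big(1+\min_If\Big)^{\frac12}\int_I\cG .
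\]
Moreover, $u\in L^2((0,T);L^\infty(\T))$.
\end{lem}
\proof
If the oscillation of $\theta$ over $I$ is at most $1$, then $f\le1+\min_If$ in $I$, and we use that $|u_x|\le\sqrt f\,\cG$.
Otherwise the oscillation of $\theta^{1+b/2}$ exceeds $1$, so that $\int_I\cG\ge1$.
As in (\ref{ux}) we have $|u_x|\le\cG+\rho f$, and $\int\rho f\le C\le C\int_I\cG$.
The same pointwise bound gives $\|u\|_\infty\le\frac1M\int\rho|u|+\|u_x\|_1\le C+\|\cG\|_2$.
\qed

This allows us to test the momentum equation by averages of $u$.

\begin{lem}\label{l12}
For all $\vp\in C_0^\infty(\T\times[0,\infty))$,
\begin{equation}\label{kin}
-\frac12\int_0^\infty\!\!\int\rho u^2(\vp_t+u\vp_x)-\frac12\int\rho_0u_0^2\vp(\cdot,0)=-\int_0^\infty\!\!\int\sig(\vp u)_x .
\end{equation}
\end{lem}
\proof
Let $\frac1h\in\N$ be large, and let $e_j$ denote the piecewise affine hat functions on the grid $(jh)_j$ in $\T$.
By Lemma \ref{l10}, $m_j:=\int\rho e_j$ and $p_j:=\int\rho ue_j$ are absolutely continuous in time, attain their initial values, and satisfy
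\[
m_j'=\int\rho ue_{jx}\in L^\infty_{loc}([0,\infty)),\qquad p_j'=\int(\rho u^2-\sig)e_{jx}\in L^2_{loc}([0,\infty)).
\]
We put $U_j:=p_j/m_j$ if $m_j>0$, and $U_j:=u(jh,t)$ otherwise. For a.e.~$t$, the number $U_j$ is then a value of $u(\cdot,t)$ on $\supp e_j$.
The function $k_j:=\frac12m_jU_j^2$ is absolutely continuous with
\[
k_j'=U_jp_j'-\tfrac12U_j^2m_j' .
\]
To see this, we differentiate $\frac{p_j^2}{2(m_j+\delta)}$ and let $\delta\searrow0$. Dominated convergence applies because
$|U_j|\le\|u\|_\infty\in L^2_{loc}([0,\infty))$, and $m_j'=p_j'=0$ a.e.~in $\{m_j=0\}$.

We multiply by $\vp_j:=\vp(jh,\cdot)$, integrate, and sum over $j$. With $\vp^h:=\sum_j\vp_je_j$ and $z^h:=\sum_j\vp_jU_je_j$, the result is
\begin{align}
-\sum_j\bigg\{\int_0^\infty k_j\vp_j'+k_j(0)\vp_j(0)\bigg\}
={}&\frac12\int_0^\infty\!\!\int\rho u^3\vp^h_x-\int_0^\infty\!\!\int\sig z^h_x\nonumber\\
&-\frac12\sum_j\int_0^\infty\!\!\int\rho u(u-U_j)^2\vp_je_{jx}.\label{disc}
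\end{align}
Now let $h\searrow0$. We have $2k_j=\int\rho u^2e_j-\int\rho(u-U_j)^2e_j$, and $U_j$ minimizes the last integral among all constants.
As $C^0(\T)$ is dense in $L^2(\rho\,dx)$, it follows that $\sum_j\int\rho(u-U_j)^2e_j\to0$ for $t=0$ and for a.e.~$t>0$, with the bound $\int\rho u^2$.
Thus the left-hand side of (\ref{disc}) converges to the corresponding terms in (\ref{kin}).
The first term on the right converges since $\rho u^3$ is locally integrable.

For the other two terms, let $I_j:=[jh,(j+1)h]$, $I_j^*:=I_{j-1}\cup I_j\cup I_{j+1}$ and $o_j:=\int_{I_j^*}|u_x|$.
On $I_j$ we have $|u-U_j|\le o_j$, $|u-U_{j+1}|\le o_j$ and $|z^h_x|\le C(\frac{o_j}h+\|u\|_\infty)$, and Lemma \ref{l11} gives
\begin{equation}\label{osc}
\frac{o_j^2}h\le C\Big(1+\min_{I_j}f\Big)\int_{I_j^*}\cG^2 .
\end{equation}
For a.e.~$t$, the functions $z^h$ are bounded in $W^{1,2}(\T)$ and converge uniformly to $\vp u$, whence $\int\sig z^h_x\to\int\sig(\vp u)_x$.
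Since $(1+f)\sig^2\le2\cG^2$, (\ref{osc}) provides the integrable majorant
\[
\int|\sig z^h_x|\le C\|u\|_\infty\|\sig\|_1+C\sum_j\bigg(\int_{I_j}(1+f)\sig^2\bigg)^{\frac12}\bigg(\int_{I_j^*}\cG^2\bigg)^{\frac12}
\le C+C\int\cG^2 .
\]
Again by (\ref{osc}), the integrand in time of the last term in (\ref{disc}) is bounded by
\[
C\sum_j\frac{o_j^2}h\int_{I_j}\rho|u|\le C\bigg(\max_j\int_{I_j}\rho|u|(1+f)\bigg)\int\cG^2 .
\]
As $|u|(1+f)\le C(1+E)$, the maximum is bounded and tends to $0$ for a.e.~$t$.
Thus (\ref{kin}) follows from (\ref{disc}) by dominated convergence.
\qed

We only need to collect what has been shown.

\medskip\noindent
{\sc Proof} of Theorem \ref{main}.\quad
Let $(\rho,u,\theta)$ be as in Lemma \ref{l7} and Lemma \ref{l9}.
Lemma \ref{l10} provides (\ref{reg}), (\ref{ent}) and the first three identities in Definition \ref{dw}.
It also gives all the required integrability properties, because $|\sig u_x|\le\cG^2$.
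Subtracting (\ref{kin}) from (\ref{w}) with $G=E$, we obtain (\ref{w}) with $(G,F,S)=(c\theta,q,\sig u_x)$.

If the data are symmetric, we choose the nodes in Section \ref{s2} such that $x_{n-j}=1-x_j$.
By uniqueness for the linear problems in Lemma \ref{l1}, even pairs $(\hat v,\hat\theta)$ then lead to odd $u$ and even $(v,\theta)$.
Schauder's theorem can hence be applied in the subspace of even pairs, and the limit inherits the symmetry.
\qed

\end{document}
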